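# Hydrodynamic limits for surface diffusion with integer heights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two predicted fourth-order scaling limits of the Arrhenius (broken-bond) model of a crystal surface, at every temperature and for all times. The first is the equation proposed by Krug, Dobbs and Majaniemi in 1995 for the one-dimensional solid-on-solid model. The second is the exponential equation proposed by Marzuola and Weare in 2013 for the discrete Gaussian model. We obtain the second in every dimension, without assuming that the solution stays smooth.

## 1. The problem and the results

### The model

Let $\mathbb T_N^d=(\mathbb Z/N\mathbb Z)^d$ with $N\ge3$. A surface is a function $h:\mathbb T_N^d\to\mathbb Z$, taken modulo additive constants. Let $V:\mathbb Z\to\mathbb R$ be even and convex, with $V(0)=0<V(1)$. The inverse temperature is absorbed in $V$. Put
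$$H(h)=\sum_{\{x,y\}}V(h_x-h_y),\qquad \pi(h)=e^{-H(h)},\qquad r_x(h)=\frac{\pi(h-e_x)}{\pi(h)},$$
where the sum is over nearest-neighbour edges and $e_x$ is the indicator of $x$. For each $x$ and each neighbour $y\sim x$, the process $h(t)$ jumps from $h$ to $h-e_x+e_y$ at rate $N^4r_x(h)$. The choice $V(z)=K|z|$ is the solid-on-solid (SOS) model, and $V(z)=Kz^2$ is the discrete Gaussian model.

Let $U_N(h)$ be the function on $\mathbb T^d=(\mathbb R/\mathbb Z)^d$ equal to $N^{-\gamma}(h_x-\bar h)$ on the cell $x/N+[0,1/N)^d$. Here $\bar h$ is the mean height. We consider two scalings.

| Scaling | Dimension | $\gamma$ | Energy scale $n$ | Hilbert space $X$ |
|---|---|---|---|---|
| smooth | $d=1$ | $1$ | $N$ | mean-zero $H^{-1}(\mathbb T)$ |
| rough | any $d$ | $2$ | $N^{d+2}$ | mean-zero $L^2(\mathbb T^d)$ |

The inner product on $H^{-1}$ is $\int f\,(-\partial^2)^{-1}g$. We start from deterministic surfaces $h^N$ satisfying
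$$H(h^N)\le C_0n,\qquad U_N(h^N)\to u_0\ \text{ in }L^2. \tag{1}$$

Write $w_i=e^{-V(i)}$ and $\Lambda(\lambda)=\log\sum_{i\in\mathbb Z}w_ie^{\lambda i}$. The surface tension $\sigma$ is the Legendre transform of $\Lambda$.

**Theorem 1 (smooth scaling).** *Let $d=1$. Suppose that $V(z)=K|z|$ or that $V(z)/|z|\to\infty$. Under (1), for every $t\ge0$,*
$$\mathbb E\,\|U_N(h(t))-u(t)\|_{L^2}^2\to0. \tag{2}$$
*Here $u$ is the unique element of $C([0,\infty);X)$ that starts at $u_0$, is locally Lipschitz on $(0,\infty)$, has $u(t)\in H^3$ for all $t>0$, and satisfies*
$$\partial_tu=-\partial_\theta^3\,\sigma'(\partial_\theta u)\quad\text{for a.e. }t. \tag{3}$$

This covers $V(z)=K|z|^s$ for all $K>0$ and $s\ge1$.

**Theorem 2 (rough scaling).** *Let $d\ge1$, $V(z)=Kz^2$ and $\beta=2K$. Under (1), the convergence (2) holds for every $t\ge0$, where $u$ is the gradient flow in $X$, started at $u_0$, of*
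$$\Phi(u)=\frac1\beta\int e^{-\beta(\Delta u)_{\rm ac}}.$$
*We set $\Phi(u)=\infty$ unless $\Delta u$ is a measure with nonnegative singular part, and $(\Delta u)_{\rm ac}$ is the density of its absolutely continuous part. The limit solves*
$$\partial_tu=\Delta e^{-\beta(\Delta u)_{\rm ac}}, \tag{4}$$
*and it agrees with the classical solution for as long as one exists.*

By conditioning, both theorems give convergence in probability for random initial data, provided $H(h^N)/n$ is tight and $U_N(h^N)\to u_0$ in probability.

### Previous results

Krug, Dobbs and Majaniemi [KDM] derived (3) for the SOS model by physical arguments. Marzuola and Weare [MW] extended the prediction to other potentials, introduced the rough scaling, and supported both limits by heuristics and simulations.

Rigorous fourth-order limits were known for diffusions with *real* heights. Nishikawa [N] treated the conservative Ginzburg–Landau $\nabla\phi$ model. Savu [S] treated a nongradient model with quadratic potential and explicitly left the discrete SOS model open.

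For integer heights, Katsevich [K] proved properties of the local equilibrium in the rough scaling, conditional on numerically verified hypotheses. She records that "none of these hydrodynamic limits have been proven rigorously". I know of no later proof. Gao, Liu and Lu [GLL] developed the gradient-flow theory of (4), including the singular part of $\Delta u$.

Theorems 1 and 2 establish both limits with no hypothesis beyond (1). We do not treat the smooth scaling for $d\ge2$, the rough scaling for nonquadratic $V$, or Metropolis rates.

### Method

Mielke, Schlichting and Stephan [MSS] derive the fourth-order DLSS equation from the rate equations of the reactions $X_{k-1}+X_{k+1}\rightleftharpoons2X_k$. They control the squared differences of the square roots of the forward and backward reaction rates, and then pass to the limit in a variational inequality.

In one dimension, a hop of an atom changes three consecutive slopes by $\pm(1,-2,1)$, so surface diffusion has the same stoichiometry. We apply their idea to its master equation. The reaction rates become measures $q_x$ on surfaces, and the dissipation becomes an $H^1$ bound on $x\mapsto\sqrt{q_x}$. We show that this bound alone identifies the chemical potential. No spectral gap estimate is needed.

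We also use the entropy production bound of [GPV] and Hilbert-norm comparison as in [FS, N], in the form of an evolution variational inequality [AGS]. Identity (5) below is of Georgii–Nguyen–Zessin type, and Lemma 5 constructs a discrete Stein kernel.

## 2. Dissipation

Write $p[F]=\sum_hp(h)F(h)$. For a probability measure $p$ on surfaces, define
$$q_x(\eta)=p(\eta+e_x)\,r_x(\eta+e_x)=\pi(\eta)\,\frac{p(\eta+e_x)}{\pi(\eta+e_x)}.$$
Equivalently,
$$q_x[G]=p[r_x\,G(\cdot-e_x)]. \tag{5}$$
Up to the factor $N^4$, the numbers $q_x(\eta)$ and $q_y(\eta)$ are the forward and backward fluxes of the reaction $\eta+e_x\rightleftharpoons\eta+e_y$. Set
$$\mathcal I(p)=\frac{N^4}{n}\sum_{\{x,y\}}\sum_\eta\Big(\sqrt{q_x(\eta)}-\sqrt{q_y(\eta)}\Big)^2.$$

Call $p$ **tame** if $p\le e^{C_0n}\pi$. In that case also $q_x\le e^{C_0n}\pi$.

A surface is determined by its increments on a spanning tree, and $V(z)\ge V(1)|z|$. Hence $\sum_he^{-H(h)/4}\le e^{CN^d}$. We can therefore fix $M$ so that
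$$e^{C_0n}\,\pi\big[(1+H)^2\,1_{H>Mn}\big]\le Ce^{-n}.$$
Let $\mathcal G=\{H\le Mn\}$. Under any measure bounded by $e^{C_0n}\pi$, an integrand bounded by $N^C(1+H)^2$ contributes $O(e^{-n/2})$ outside $\mathcal G$. We call such terms negligible. Note that $\|U_N\|_\infty\le CH$.

On $\mathcal G$ we have $\|U_N(\cdot+s)-U_N\|_{L^2}^2\le C|s|$. This follows from the total variation bound in the smooth case and from the discrete $H^1$ bound in the rough case. By the Kolmogorov–Riesz theorem, $U_N(\mathcal G)$ lies in a compact subset of $L^2$ independent of $N$.

**Lemma 3.** *The process does not explode, its law $p_t$ is tame, and $\int_0^\infty\mathcal I(p_t)\,dt\le C$.*

*Proof.* The measure $\pi$ is reversible, and $\pi[r_x]=\pi[1]<\infty$. The jump chain thus has a finite invariant measure of full support. It is recurrent, which excludes explosion. Tameness follows from $p_0\le e^{C_0n}\pi$ and invariance of $\pi$.

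Suppress the jumps that leave the finite set $\{H\le L\}$. For this chain, the entropy $\sum p\log(p/\pi)$ starts at $H(h^N)\le C_0n$ and stays above $-\log\pi[1]\ge-Cn$. It decreases at rate
$$N^4\sum(q_x-q_y)\log(q_x/q_y)\ \ge\ 4N^4\sum(\sqrt{q_x}-\sqrt{q_y})^2,$$
where the sums run over the allowed reactions. As $L\to\infty$ the laws converge pointwise, by non-explosion. Fatou's lemma finishes the proof. ∎

## 3. Reduction to a static inequality

In this section, norms and inner products without a subscript are those of $X$.

### The limiting flows

We use the following theorem [B, Theorems 3.1 and 3.2]. Let $\Phi:X\to(-\infty,\infty]$ be convex and lower semicontinuous, with dense domain. For each $u_0\in X$ there is a unique continuous curve $u(t)=S_tu_0$ starting at $u_0$, locally Lipschitz for $t>0$, with $-\dot u\in\partial\Phi(u)$ a.e. Moreover, $\partial\Phi(u(t))\neq\emptyset$ for every $t>0$, and each $S_t$ is a contraction. If $\partial\Phi(u_0)\ne\emptyset$, the curve is Lipschitz on $[0,\infty)$.

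**Smooth case.** The function $\Lambda$ is finite exactly on an interval $(-\lambda_*,\lambda_*)$, and $\Lambda'$ is a diffeomorphism from this interval onto $\mathbb R$ with inverse $\sigma'$. For superlinear $V$ we have $\lambda_*=\infty$. For SOS we have $\lambda_*=K$ and $\Lambda'(\lambda)=\sinh\lambda/(\cosh K-\cosh\lambda)$. Since $1/|\theta|$ is not integrable, the following holds in both cases.

$(*)$ If $\lambda$ is Lipschitz on a bounded interval, $|\lambda|<\lambda_*$ a.e., and $\Lambda'(\lambda)\in L^1$, then $\sup|\lambda|<\lambda_*$.

Let $\Phi$ be the lower semicontinuous envelope in $X$ of the functional equal to $\int\sigma(u')$ on $H^3\cap X$ and to $\infty$ elsewhere. For $u,v\in H^3\cap X$, convexity gives
$$\int\sigma(v')-\int\sigma(u')\ \ge\ \int\sigma'(u')(v'-u')=\langle\partial^3\sigma'(u'),v-u\rangle. \tag{6}$$
The right side is continuous in $v\in X$. So for $u\in H^3\cap X$ we have $\Phi(u)=\int\sigma(u')$ and $\partial^3\sigma'(u')\in\partial\Phi(u)$.

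These are all the subgradients of $\Phi$. Since $\partial\Phi$ is monotone, it suffices to solve $u+\partial^3\sigma'(u')=f$ in $H^3\cap X$ for each $f\in X$. Minimize
$$\int\Big(\Lambda(\lambda)+\tfrac12|\lambda''|^2\Big)+f(\lambda')$$
over $\lambda\in H^2(\mathbb T)$. A minimizer exists because $\Lambda(\lambda)\ge|\lambda|-V(1)$. Comparing it with $(1-s)\lambda$ and letting $s\downarrow0$ gives $\int\lambda\Lambda'(\lambda)<\infty$ by Fatou's lemma. By $(*)$, $\sup|\lambda|<\lambda_*$. The Euler–Lagrange equation $\Lambda'(\lambda)+\lambda''''=f'$ therefore holds. Then $u=f-\lambda'''$ has $u'=\Lambda'(\lambda)\in H^2$ and is the required solution.

Thus $S_tu_0$ is the solution described in Theorem 1.

**Rough case.** We have
$$\Phi(u)=\inf\Big\{\beta^{-1}\int e^{-\beta g}:\ g\in L^1,\ g\le\Delta u\text{ as distributions}\Big\}, \tag{7}$$
so $\Phi$ is convex.

Lower semicontinuity follows by truncation, as in [GLL]. Suppose $u_k\to u$ and $\Phi(u_k)\to\ell<\infty$. The functions $\min((\Delta u_k)_{\rm ac},L)$ are bounded in $L^2$, and any weak limit $g$ satisfies $g\le\Delta u$. Hence $\Phi(u)\le\ell+\beta^{-1}e^{-\beta L}$ for every $L$.

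Differentiating $\Phi$ in smooth directions shows that any subgradient at $u$ equals $-\Delta e^{-\beta(\Delta u)_{\rm ac}}$. For smooth $u$ this function is a subgradient, by (7) and convexity of the exponential. This proves the last sentence of Theorem 2.

In both cases $\Phi$ is bounded below and translation invariant. By Jensen's inequality, mollification does not increase it.

### The static inequality

Write $U_N(h+e_x)=U_N(h)+\varepsilon_x$. The norm of $\varepsilon_x$ does not depend on $x$. The forward equation reads
$$\frac d{dt}p_t[F]=N^4\sum_x\sum_{y\sim x}q_x\big[F(\cdot+e_y)-F(\cdot+e_x)\big].$$
For $F=\frac12\|U_N-v\|^2$, the sums converge absolutely by tameness and the terms quadratic in $\varepsilon$ cancel. The right side is then
$$\mathcal A_N(p,v):=N^4\sum_x\sum_{y\sim x}q_x\big[\langle U_N-v,\varepsilon_y-\varepsilon_x\rangle\big]. \tag{8}$$

**Proposition 4.** *Let $v\in X$ be smooth. In both scalings the following hold.*

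*(a) For each $\delta>0$, all large $N$ and all tame $p$, we have $\mathcal A_N(p,v)\le C_\delta+\delta\,\mathcal I(p)$, uniformly for $v$ bounded in $C^2$.*

*(b) Along a sequence $N\to\infty$, let $p=p^N$ be tame with $\mathcal I(p)$ bounded. Suppose that $U_N$ under $p$ converges in law in $L^2$ to $U$. Then*
$$\limsup\mathcal A_N(p,v)\le\Phi(v)-\mathbb E\,\Phi(U).$$

*Proof of Theorems 1 and 2, given Proposition 4.* Take a smooth $v_0\in X$. Let $v(t)=S_tv_0$, which is Lipschitz in time, and let $v^\epsilon$ be its spatial mollification. Then
$$\frac d{dt}\,\tfrac12p_t\big[\|U_N-v^\epsilon\|^2\big]\le W_N(t)+C\big(\|\dot v^\epsilon-\dot v\|+\|v^\epsilon-v\|\big), \tag{9}$$
where $W_N(t)=\mathcal A_N(p_t,v^\epsilon)-p_t[\langle\dot v,U_N-v\rangle]$.

Fix $\delta>0$ and a time at which $-\dot v\in\partial\Phi(v)$. We claim that
$$\limsup_N\big(W_N(t)-\delta\,\mathcal I(p_t)\big)\le0.$$
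Along a subsequence with $\mathcal I(p_t)\to\infty$, this follows from (a) applied with $\delta/2$. Along a subsequence with $\mathcal I(p_t)$ bounded, extract a limit in law $U$. Then (b) and $\Phi(v^\epsilon)\le\Phi(v)$ give
$$\limsup W_N(t)\le\mathbb E\big[\Phi(v)-\Phi(U)-\langle\dot v,U-v\rangle\big]\le0.$$

By (a), $W_N-\delta\mathcal I$ is uniformly bounded above on bounded time intervals. Fatou's lemma and Lemma 3 yield $\limsup_N\int_0^tW_N\le C\delta$. Integrate (9), and let $N\to\infty$, then $\delta\to0$, then $\epsilon\to0$. This gives
$$\limsup_N\mathbb E\|U_N(h(t))-S_tv_0\|^2\le\|u_0-v_0\|^2.$$
Letting $v_0\to u_0$ proves convergence in $X$. The topologies of $X$ and $L^2$ agree on compact subsets of $L^2$, and the complement of $\mathcal G$ is negligible. This proves (2). ∎

## 4. Proposition 4 in the smooth scaling

Let $z_x=h_{x+1}-h_x$. Adding an atom at $x$ raises $z_{x-1}$ by one and lowers $z_x$ by one. On $\mathcal G$ we have $\sum_x|z_x|\le M'N$, where $M'=M/V(1)$. Let $\nu_\lambda(i)=w_ie^{\lambda i-\Lambda(\lambda)}$.

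### 4.1 A bounded kernel

For $b:\mathbb Z^2\to\mathbb R$, write $b_x=b(z_{x-1},z_x)$ and
$$\hat b(i,j)=\frac{w_{i-1}w_{j+1}}{w_iw_j}\,b(i-1,j+1).$$
Thus $\hat b_x=r_x\,b_x(\cdot-e_x)$.

**Lemma 5.** *For $a\in\mathbb Z$, let $g_a(i)=1_{i\ge a}$. There is a bounded, strictly positive function $b^a$ such that*
$$\hat b^a(i,j)-b^a(i,j)=g_a(i)-g_a(j),\qquad(\nu_\lambda\otimes\nu_\lambda)[b^a]=\frac d{d\lambda}\nu_\lambda[g_a].$$

*Proof.* Let $b^a(i,j)$ be the sum of $w_kw_l/(w_iw_j)$ over all pairs $(k,l)$ with
$$k+l=i+j,\qquad l<a\le k,\qquad l\le i<k.$$
The admissible $k$ form a half-line, so $b^a>0$. By convexity of $V$, the terms are at most one and are nonincreasing in $k$. After at most $|a|$ terms we have $k\ge0\ge l$, and from then on successive ratios are at most $e^{-2V(1)}$. Hence $b^a$ is bounded.

The function $\hat b^a$ is the same sum with the last condition replaced by $l<i\le k$. The difference is $1_{j<a\le i}-1_{i<a\le j}=g_a(i)-g_a(j)$. Finally,
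$$(\nu_\lambda\otimes\nu_\lambda)[b^a]=\sum_{l<a\le k}(k-l)\nu_\lambda(k)\nu_\lambda(l)=\operatorname{Cov}_{\nu_\lambda}(g_a(z),z).\qquad∎$$

Set $c=b^1$ and $\Gamma(\lambda)=\nu_\lambda[g_1]$. Then $\Gamma$ is a diffeomorphism from $(-\lambda_*,\lambda_*)$ onto $(0,1)$, with bounded derivative.

For an arc $J\subset\mathbb T_N$, put $B_J=N^{-1}\sum_{y\in J}c_y$. On $\mathcal G$, at most $N/4$ sites have $\max(|z_{y-1}|,|z_y|)>8M'$. Hence there is $b_0>0$ such that
$$B_J\ge b_0\quad\text{on }\mathcal G\text{ whenever }|J|\ge N/2. \tag{10}$$

### 4.2 The chemical potential

Define $Q(\eta)=\max_xq_x(\eta)$, and define $m_x(\eta)\in[-N,0]$ by
$$q_x=(1+m_x/N)\,Q,$$
with $m_x=0$ where $Q=0$. Note that $Q\le e^{C_0N}\pi$. Let $m$ be the piecewise linear function on $\mathbb T$ with $m(x/N)=m_x$.

We have $\max m=0$ and $Q\,(m_{x+1}-m_x)^2\le4N^2(\sqrt{q_{x+1}}-\sqrt{q_x})^2$. Therefore
$$Q\big[\|m\|_\infty^2\big]\le Q\big[\|m'\|_{L^2}^2\big]\le4\mathcal I. \tag{11}$$
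Since $q_y[c_y]=p[\hat c_y]\le C$, the bounds (10) and (11) give
$$b_0\,Q[1_{\mathcal G}]\le Q[B_{\mathbb T_N}]\le C+CN^{-1}(Q[1]\,\mathcal I)^{1/2}.$$
It follows that $Q[1]\le C(1+\mathcal I/N^2)$.

Next we rewrite (8). Let $f_x$ be the average of $(-\partial^2)^{-1}(U_N-v)$ over cell $x$. Then $\langle U_N-v,\varepsilon_x\rangle=N^{-2}f_x$, and
$$N^2(f_{x+1}-2f_x+f_{x-1})=-\int k_x\,(U_N-v).$$
Here the $k_x$ are quadratic B-splines. Each is a probability density supported within $2/N$ of $x/N$, and $N^{-1}\sum_xk_x=1$. Since $U_N-v$ has mean zero,
$$\mathcal A_N=-Q\Big[\int\tilde m\,(U_N-v)\Big],\qquad\tilde m=\frac1N\sum_xm_xk_x. \tag{12}$$
Moreover, $\|\tilde m\|_\infty\le\|m\|_\infty$ and $\|\tilde m-m\|_\infty\le CN^{-1/2}\|m'\|_{L^2}$.

On $\mathcal G$ we have $\|U_N\|_\infty\le C$. Thus $|\mathcal A_N|\le C(1+\mathcal I^{1/2}+\mathcal I/N)$, which proves (a).

From now on $\mathcal I\le C$. Put $R=p+(1+\|m\|_\infty)Q$. Then
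$$R\Big[N^{-1}\sum_x(1+|z_x|)\Big]\le C. \tag{13}$$
Call $F=F_N$ **slow** if $|F|\le C$ and $|F(h+e_y)-F(h)|\le C/N$ for all $h$ and $y$.

The measures $p$ and $Q$ can be mutually singular, because the volume is conserved. The next lemma shows that they nevertheless agree to order $1/N$ on half of the circle.

**Lemma 6.** *Let $F$ be slow and $|G|\le C(1+H)$. Suppose that $G$ is unchanged by adding an atom anywhere in an arc $J$ with $|J|\ge N/2$. Then, for every $x$,*
$$|Q[GF]-p[GF]|+|q_x[GF]-p[GF]|\le\frac CN\,R[|G|]+Ce^{-N/2}.$$

*Proof.* The function $\tilde F=F/\max(B_J,b_0)$ is slow. For $y\in J$, (5) gives
$$q_y[c_yG\tilde F]=p[\hat c_yG\tilde F(\cdot-e_y)].$$
Replacing $q_y$ by $Q$ and $\tilde F(\cdot-e_y)$ by $\tilde F$ costs at most $CN^{-1}R[|G|]$.

Sum over $y\in J$ and divide by $N$. By Lemma 5 the sum of $\hat c_y-c_y$ telescopes, so $N^{-1}\sum_{y\in J}\hat c_y=B_J+O(1/N)$. Hence
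$$|Q[B_JG\tilde F]-p[B_JG\tilde F]|\le CN^{-1}R[|G|].$$
By (10), $B_J\tilde F=F$ on $\mathcal G$. Replacing $Q$ by $q_x$ costs another term of the same size. ∎

### 4.3 Identification of the limit

Consider the measures
$$\alpha^N_{ij}=\frac1N\sum_x1_{z_{x-1}=i,\,z_x=j}\,\delta_{x/N},\qquad\zeta^N=\frac1N\sum_x|z_x|\,\delta_{x/N},$$
with the weak topology. Put $Y_N=(U_N,(\alpha^N_{ij}),\zeta^N)$. On $\mathcal G$, it takes values in a fixed compact set.

Lemma 6 gives $Q[1]\to1$. By (11), along a subsequence, $(Y_N,m)$ under $Q$ converges in law to some $(Y,\mathfrak m)$. Here $m$ carries the uniform topology, and $\mathbb E\|\mathfrak m\|_{H^1}^2<\infty$. It suffices to prove (b) along such subsequences.

A *cylinder function* is a bounded Lipschitz function of finitely many integrals of the components of $Y_N$ against smooth functions. Cylinder functions are slow, and they determine the law. By Lemma 6 with $G=1$, the limit of $Y_N$ under $p$ is therefore also $Y$. We write $Y=(U,(\alpha_{ij}),\zeta)$.

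Each $\alpha_{ij}$ has a density with values in $[0,1]$, which we denote by the same symbol. On $\mathcal G$, the fraction of sites with $|z_x|\ge L$ is at most $M'/L$. Consequently $\sum_{i,j}\alpha_{ij}=1$, and for every bounded $b$,
$$N^{-1}\sum_xb_x\delta_{x/N}\to\sum_{i,j}b(i,j)\,\alpha_{ij}$$
jointly with $Y_N$. The two marginals of $(\alpha_{ij})$ coincide. Call them $(\alpha_i)$, and put $\alpha_i^\epsilon(\theta)=\epsilon^{-1}\int_\theta^{\theta+\epsilon}\alpha_i$.

For fixed $\epsilon$, the empirical averages over windows of $\lfloor\epsilon N\rfloor$ sites converge jointly in law to $\alpha_i^\epsilon$ in the uniform norm. This holds because they change by $O(1/(\epsilon N))$ from one site to the next.

**Step 1: neighbouring slopes are independent.** Fix $i,j$, and let $b=b^j-b^{j+1}$. Then $\hat b_y-b_y=1_{z_{y-1}=j}-1_{z_y=j}$.

For $x<y\le x+N/4$, adding an atom at $y$ does not change $z_{x-1}$. Apply (5) and Lemma 6 to $G=1_{z_{x-1}=i}\,b_y$ and a cylinder function $F$. This gives
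$$p\big[1_{z_{x-1}=i}\,(\hat b_y-b_y)F\big]=O(1/N).$$
Summing over $y=x+1,\dots,x+k$, with $k\le N/4$, we obtain
$$\big|p\big[1_{z_{x-1}=i}\,(1_{z_x=j}-1_{z_{x+k}=j})F\big]\big|\le Ck/N.$$
Multiply by $\phi(x/N)$ with $\phi$ smooth, and average over $x$ and $1\le k\le\epsilon N$. In the limit,
$$\Big|\mathbb E\Big[F\int\phi\,(\alpha_{ij}-\alpha_i\alpha_j^\epsilon)\Big]\Big|\le C\epsilon.$$
Letting $\epsilon\to0$ shows that, almost surely, $\alpha_{ij}=\alpha_i\alpha_j$ a.e.

**Step 2: the slopes have a Gibbs law.** For finitely supported $b$, (5) and Lemma 6 give $p[(\hat b_x-b_x)F]=O(1/N)$. Hence $\sum_{i,j}(\hat b-b)(i,j)\,\alpha_{ij}=0$. Take $b$ to be the indicator of $(i,i)$ and use Step 1:
$$\frac{\alpha_{i-1}}{w_{i-1}}\cdot\frac{\alpha_{i+1}}{w_{i+1}}=\Big(\frac{\alpha_i}{w_i}\Big)^2.$$
Some $\alpha_i$ is positive, so all are, and the sequence $\alpha_i/w_i$ is geometric. Since $\sum_i\alpha_i=1$, we get
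$$\alpha_i(\theta)=\nu_{\lambda(\theta)}(i)\quad\text{with }|\lambda(\theta)|<\lambda_*\text{ for a.e. }\theta.$$

**Step 3: rare large slopes carry no macroscopic height.** Let $\varrho=\sum_i|i|\alpha_i$. Then $\zeta^c:=\zeta-\varrho\,d\theta$ is a nonnegative measure, and in particular $\varrho\in L^1$. We claim that $\zeta^c=0$. For superlinear $V$ this follows from $H\le MN$ by uniform integrability.

For SOS, repeat the argument of Step 1 with $F=1$, $b=b^0-b^1$ and $G=(|z_x|-L)_+\,b_y$. The factor $(|z_x|-L)_+$ changes under the addition of an atom at $y$ only when $y=x+1$. The change is at most $1_{|z_x|\ge L}$. The factor also vanishes when $z_x=0$. Using (13), we obtain
$$\frac1N\sum_xp\big[(|z_x|-L)_+\,1_{z_{x+k}=0}\big]\le C\Big(\frac kN+\frac1L\Big).$$
The limit of $N^{-1}\sum_x(|z_x|-L)_+\delta_{x/N}$ dominates $\zeta^c$. Average over $k\le\epsilon N$, and let $N\to\infty$ and then $L\to\infty$. This gives
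$$\mathbb E\int\epsilon^{-1}\alpha_0^\epsilon\,d\zeta^c\le C. \tag{14}$$

For SOS, the largest atom of $\nu_\lambda$ is at $0$. At least half of its mass lies in $[-2\varrho,2\varrho]$, so $\alpha_0\ge1/(8\varrho+2)$. By Cauchy–Schwarz, for every $\theta$,
$$\epsilon^{-1}\alpha_0^\epsilon(\theta)\ge\Big(\int_\theta^{\theta+\epsilon}(8\varrho+2)\Big)^{-1}\to\infty\qquad(\epsilon\to0).$$
Fatou's lemma and (14) prove the claim.

The derivative of $U_N$ is $N^{-1}\sum_xz_x\delta_{(x+1)/N}$. Since $\zeta^c=0$, truncating the slopes and passing to the limit gives
$$U'=\sum_ii\,\alpha_i=\Lambda'(\lambda)\in L^1. \tag{15}$$
In particular, $\lambda$ is a function of $U$.

**Step 4: the Gibbs–Thomson relation.** Let $F$ be a cylinder function of $U_N$ alone. Adding an atom changes it by $O(N^{-2})$. For $x$ and $y$ at distance at least two, (5) therefore gives
$$p\big[\big((\hat c_x-c_x)c_y-c_x(\hat c_y-c_y)\big)F\big]=\frac1NQ\big[(m_x-m_y)c_xc_yF\big]+O(N^{-2}). \tag{16}$$

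Put $\chi=\Gamma'(\lambda)$ and $\mu=\mathbb E[\mathfrak m\mid U]$. Then $\chi$ is bounded and positive a.e., and $\mu\in H^1$ almost surely. Define the distribution
$$T(\phi)=\int\phi'\,\Gamma(\lambda)-\int\phi\,\mu\chi.$$
Take smooth $\phi,\psi$ with disjoint supports. Multiply (16) by $N^{-1}\phi(x/N)\psi(y/N)$ and sum over $x$ and $y$. By Lemma 5 and Steps 1 and 2, jointly in law,
$$\sum_x\phi(\tfrac xN)(\hat c_x-c_x)\to\int\phi'\,\Gamma(\lambda),\qquad\frac1N\sum_x\phi(\tfrac xN)c_x\to\int\phi\chi.$$
Under $Q$ we also have $N^{-1}\sum_x\phi(x/N)m_xc_x\to\int\phi\,\mathfrak m\chi$, and (11) supplies uniform integrability. Since $F$ is arbitrary and $\lambda$ is a function of $U$,
$$T(\phi)\int\psi\chi=T(\psi)\int\phi\chi\quad\text{a.s.} \tag{17}$$
By separability, this holds simultaneously for all such pairs $\phi,\psi$.

Any two nonnegative bump functions supported in short arcs are both disjoint from a third. So $T(\psi)/\int\psi\chi$ takes a common value $\kappa$ on all of them. By (17) and a partition of unity, $T=\kappa\chi$. In other words,
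$$\partial_\theta\Gamma(\lambda)=-(\mu+\kappa)\,\Gamma'(\lambda).$$

Thus $\Gamma(\lambda)$ has a Lipschitz representative. On the open set where this representative lies in $(0,1)$, which has full measure, the chain rule gives
$$\lambda'=-(\mu+\kappa). \tag{18}$$
At an endpoint of a component of this set, $|\lambda|$ would tend to $\lambda_*$. That is impossible by (18), (15) and $(*)$. Hence the set is the whole circle. It follows that $\lambda\in H^2$, $U\in H^3$ and $\lambda=\sigma'(U')$.

**Step 5: conclusion.** By (11), we may pass to the limit in (12). Using (18), $\int(U-v)=0$ and (6),
$$\lim\mathcal A_N=-\mathbb E\int\mu\,(U-v)=\mathbb E\int\sigma'(U')(v'-U')\le\Phi(v)-\mathbb E\,\Phi(U).$$
This proves (b) and completes the proof of Theorem 1. ∎

## 5. Proposition 4 in the rough scaling

For lattice functions, write $(\Delta h)_x=\sum_{y\sim x}(h_y-h_x)$. Let $\xi=\Delta h$. Then
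$$r_x=e^{-\beta\xi_x-\beta d}.$$
Removing an atom at $x$ raises $\xi_x$ by $2d$, so (5) gives the exact identity
$$q_x[e^{\beta\xi_x}]=e^{\beta d}. \tag{19}$$
Let $v^N$ be the lattice function of cell averages of $v$. Then (8) becomes
$$\mathcal A_N=N^{-d}\sum_xq_x\big[\xi_x-N^2(\Delta v^N)_x\big]. \tag{20}$$
The quantities $N^2(\Delta v^N)_x$ are bounded by $C\|v\|_{C^2}$ and equal $\Delta v(x/N)+o(1)$ uniformly in $x$.

For each $C$ there is $C'$ such that $s+C\le C'e^{\beta s}-\frac12(1+|s|)$ for all real $s$. With (19), this gives
$$\mathcal A_N\le C-\tfrac12N^{-d}\sum_xq_x[1+|\xi_x|]. \tag{21}$$
This proves (a). To prove (b), we may pass to a subsequence along which $\mathcal A_N$ has a finite limit. The average in (21) is then bounded.

**Step 1: a stationary limit.** Let $P_N$ be the law of
$$\big(U_N,\ o/N,\ (\xi_{o+x})_{x\in\mathbb Z^d}\big),$$
where $h$ has law $p$ and $o$ is an independent uniform site. Denote the coordinates by $(U,\theta,\xi)$. By (21) and (5),
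$$P_N[r_0(1+|\xi_0|)]\le C. \tag{22}$$
Thus $r_x$ and the negative part of $\xi_x$ are uniformly integrable. Since $P_N[\xi_x]=0$, also $P_N[|\xi_x|]\le C$.

The laws $P_N$ are therefore tight. Let $P$ be a subsequential limit. It is invariant under shifts of $\xi$ with $(U,\theta)$ held fixed, and $\theta$ is uniform and independent of $U$. The variables $\xi_0$, $r_0$ and $r_0\xi_0$ are $P$-integrable.

Let $\mathcal J$ be the shift-invariant $\sigma$-field. It contains $\sigma(U,\theta)$. Put $D_\ell=\{1,\dots,\ell\}^d$ and
$$A=\limsup_{\ell\to\infty}\ \ell^{-d}\sum_{x\in D_\ell}r_x.$$
By the ergodic theorem, these averages converge almost surely and in $L^1$ to $A=P[r_0\mid\mathcal J]\in(0,\infty)$. Redefine $A=1$ wherever the limsup is $0$ or $\infty$. Then $A$ is unchanged by any modification of finitely many $\xi_x$.

**Step 2: removing one atom.** We claim that for every $x\in\mathbb Z^d$ and every measurable $G\ge0$,
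$$P\big[r_x\,G(U,\theta,\xi-\Delta e_x)\big]=P[AG]. \tag{23}$$

First let $G$ be bounded, Lipschitz in $(U,\theta)$, and dependent on finitely many coordinates of $\xi$. By (5), the left side computed under $P_N$ is
$$N^{-d}\sum_oq_{o+x}\big[G(U_N+\varepsilon_{o+x},\,o/N,\,\xi_{o+\cdot})\big].$$
Dropping $\varepsilon_{o+x}$ changes this by a term that tends to zero. For $x\sim y$, Cauchy–Schwarz and (22) give
$$N^{-d}\sum_o\|q_{o+x}-q_{o+y}\|_{\ell^1}\le C\,\mathcal I^{1/2}/N\to0.$$
By uniform integrability of $r_x$, the left side of (23) is therefore independent of $x$.

For all but finitely many $x$, it equals $P[r_xG]$. Averaging over $D_\ell$ and letting $\ell\to\infty$ gives (23) for these $G$. Both sides of (23) define finite measures, so the identity extends to all $G\ge0$.

**Step 3: the Gibbs–Thomson relation.** For finitely supported $k:\mathbb Z^d\to\mathbb Z$, put
$$Z_k=\exp\Big(\sum_xk_x(\beta\xi_x+\log A)-K\sum_{\{x,y\}}(k_x-k_y)^2\Big).$$
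Replacing $k$ by $k-e_x$ increases the last sum by $2(\Delta k)_x+2d$. Since $\beta=2K$, this gives
$$A^{-1}r_x\,Z_k(\xi-\Delta e_x)=Z_{k-e_x}(\xi).$$
Apply (23) with $G=Z_k/A$. We find $P[Z_{k-e_x}]=P[Z_k]$ for all $k$ and $x$. Hence $P[Z_k]=P[Z_0]=1$ for every $k$.

Take $k=\pm1_{D_\ell}$. Markov's inequality gives, for each $\epsilon>0$,
$$P\Big(\Big|\beta\ell^{-d}\sum_{x\in D_\ell}\xi_x+\log A\Big|>\epsilon\Big)\le2e^{-\epsilon\ell^d+2dK\ell^{d-1}}\to0.$$
By the ergodic theorem,
$$P[\xi_0\mid\mathcal J]=-\beta^{-1}\log A. \tag{24}$$

**Step 4: conclusion.** By (20) and (5),
$$\mathcal A_N=P_N\big[r_0(\xi_0+2d-\Delta v(\theta))\big]+o(1).$$
The integrand is continuous and bounded above. Use (23), (24) and the inequality $A\log(B/A)\le B-A$ with $B=e^{-\beta\Delta v(\theta)}$. We obtain
$$\lim\mathcal A_N\le P\big[A(\xi_0-\Delta v(\theta))\big]=\frac1\beta P\Big[A\log\frac BA\Big]\le\Phi(v)-\frac1\beta P[A]. \tag{25}$$

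It remains to bound $\mathbb E\,\Phi(U)$. Let $g(U,\theta)=P[\xi_0\mid U,\theta]$. Take a smooth $\phi\ge0$ and a bounded continuous $F\ge0$. Summation by parts and uniform integrability of the negative part of $\xi_0$ give
$$\mathbb E\Big[F(U)\int U\Delta\phi\Big]=\lim P_N[F(U)\phi(\theta)\xi_0]\ \ge\ \mathbb E\Big[F(U)\int\phi\,g(U,\cdot)\Big].$$
Using a countable dense family of such $\phi$, we conclude that $g(U,\cdot)\le\Delta U$ almost surely. Now (7), (24) and Jensen's inequality yield
$$\beta\,\mathbb E\,\Phi(U)\le P[e^{-\beta g}]=P\big[\exp P[\log A\mid U,\theta]\big]\le P[A].$$
Together with (25), this proves (b) and completes the proof of Theorem 2. ∎
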